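# Donsker–Varadhan asymptotics to surface order on supercritical percolation clusters

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $N_n$ be the number of sites visited up to time $n$ by simple random walk on the infinite cluster of supercritical bond percolation on $\mathbb Z^d$. Rau proved that $-\log E_0^\omega[\alpha^{N_n}]$ is almost surely of order $n^{d/(d+2)}$ and asked whether the ratio converges. We identify the limit and bound the error by $n^{(d-1)/(d+2)+o(1)}$. For $d\ge3$, and on the full lattice for $d\ge2$, the second-order term is positive and has exactly this exponent. We also show that the penalised range is close to a ball, and that averaging over the environment changes the exponent $d/(d+2)$ to $1/3$.

## 1. Results

Let $d\ge2$ and $p\in(p_c,1]$. Let $Q$ be the law of bond percolation on $\mathbb Z^d$, with infinite cluster $\mathcal C$. Put $\theta=Q(0\in\mathcal C)$ and $Q_0=Q(\cdot\mid 0\in\mathcal C)$. Let $X$ be discrete-time simple random walk on $\mathcal C$. By [BB, MP], its scaling limit is a Brownian motion with deterministic covariance $\sigma^2I$, where $\sigma>0$.

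For $\nu=\log(1/\alpha)>0$, set
$$\mathcal R_n=\{X_0,\dots,X_n\},\quad N_n=|\mathcal R_n|,\quad Z_n=Z_n(\nu)=E_0^\omega[e^{-\nu N_n}],\quad r=n^{1/(d+2)}.$$

**Previous results.** Rau [R] proved that $e^{-Cr^d}\le Z_n\le e^{-cr^d}$ for large $n$, $Q_0$-almost surely. He asked whether $r^{-d}\log Z_n$ converges, and how the average of $Z_n$ over the environment behaves. To my knowledge, his bounds are the best available for $p<1$.

For $p=1$, the limit was found by Donsker and Varadhan [DV]. Bolthausen [B] bounded the second-order term from below by $-Cr^{d-1}$. The upper bounds I know of have the form $r^{d-\gamma}$ with $\gamma<1$; see [S, BC]. A correction of order $r^{d-1}$ was predicted by Lubensky [L]. It is also known for $p=1$ that the penalised range is close to a ball [B, BC, DFSX], with boundary of size at most $r^{d-1}(\log r)^C$ [DFSX].

**New results.** Let $v_d$ be the volume of the unit ball and $\lambda_*$ its first Dirichlet eigenvalue for $-\Delta$. The function
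$$\Phi(t)=\nu\theta v_dt^d+\frac{\sigma^2\lambda_*}{2t^2}$$
has minimiser and minimum
$$\rho=\Big(\frac{\sigma^2\lambda_*}{d\nu\theta v_d}\Big)^{\frac1{d+2}},\qquad 
\kappa=\kappa(\nu)=\frac{d+2}2(\nu\theta v_d)^{\frac2{d+2}}\Big(\frac{\sigma^2\lambda_*}d\Big)^{\frac d{d+2}}.$$

**Theorem 1.** There is $c=c(d,p,\nu)>0$ such that for every $\varepsilon>0$, $Q_0$-almost surely, for all large $n$,
$$c\,r^{d-1}-r^{1+\varepsilon}\ \le\ \log Z_n+\kappa r^d\ \le\ r^{d-1+\varepsilon}.$$
If $p=1$, the term $r^{1+\varepsilon}$ can be omitted.

In particular, $n^{-d/(d+2)}\log Z_n\to-\kappa$ almost surely in every dimension $d\ge2$. If $d\ge3$ or $p=1$, then
$$\log Z_n=-\kappa\, n^{\frac d{d+2}}+n^{\frac{d-1}{d+2}+o(1)}.$$
For $d=2$ and $p<1$, the error is at most $n^{1/4+o(1)}$ in absolute value. In that case we do not determine its sign or prove a matching lower bound.

**Theorem 2.** Let $d\widehat P_n=Z_n^{-1}e^{-\nu N_n}dP_0^\omega$. For every $\varepsilon>0$, $Q_0$-almost surely,
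$$\widehat P_n\Big(\exists x\in\mathbb Z^d:\ \big|\mathcal R_n\,\triangle\,(\mathcal C\cap B(x,\rho r))\big|\le r^{d-\frac12+\varepsilon}\Big)\longrightarrow1 .$$

**Theorem 3.** If $p_c<p<1$, there are $c,C>0$ such that, for large $n$,
$$e^{-Cn^{1/3}}\le E_{Q_0}[Z_n]\le e^{-cn^{1/3}}.$$

**Method.** A perimeter penalty reduces the upper bound to a deterministic Faber–Krahn inequality on the cluster. We prove this inequality with relative error $r^{-1+o(1)}$, for arbitrarily rough sets. For the lower bound, we transplant the eigenfunction of a ball by harmonic coordinates and average over its centre. The kink of the eigenfunction at the boundary gives the positive surface term.

## 2. Notation and quoted results

Write $\Lambda_s=[-s,s]^d\cap\mathbb Z^d$, and $x\sim y$ if $\{x,y\}$ is an open edge. Functions on $\mathcal C$ are extended by zero to $\mathbb Z^d$. Functions on $\mathbb Z^d$ are extended to $\mathbb R^d$ as constants on the *cells* $x+[0,1)^d$.

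Let $\mu(x)$ be the degree of $x\in\mathcal C$, and put $m=E_Q[\mu(0)]$ and $a=m\sigma^2/2$. On $\mathcal C$, define
$$Lf(x)=\sum_{y\sim x}(f(y)-f(x)),\quad \mathcal E(f)=\sum_{\{x,y\}:\,x\sim y}(f(x)-f(y))^2,\quad \|f\|^2=\sum_x\mu(x)f(x)^2.$$
For finite $A\subset\mathcal C$, let $\lambda(A)$ be the minimum of $\mathcal E(f)/\|f\|^2$ over nonzero $f$ supported in $A$, with $\lambda(\emptyset)=\infty$. Let $\partial A$ be the set of open edges with exactly one endpoint in $A$.

The transition matrix killed outside $A$ is self-adjoint for $\mu$. By Perron–Frobenius, its norm is $1-\lambda(A)$. Hence
$$P_0^\omega(\mathcal R_n\subset A)\le\sqrt{2d|A|}\,e^{-n\lambda(A)}.\tag{1}$$

We use four published inputs.

**(I1) Heat kernel** (Dario–Gu [DG, Theorem 1]). Let $p_t(x,y)$ be the kernel of $e^{tL}$, and $\bar p_t$ the kernel of $e^{t(a/\theta)\Delta}$. For each $\varepsilon>0$, there are $C,\gamma>0$ and random variables $T_y$ with $Q(T_y\ge t)\le Ce^{-t^\gamma/C}$ such that
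$$|p_t(x,y)-\theta^{-1}\bar p_t(x-y)|\le Ct^{-\frac{d+1}2+\varepsilon}e^{-|x-y|^2/(Ct)}$$
for all $x,y\in\mathcal C$ and $t\ge\max(T_y,|x-y|)$. The walk generated by $L$ is a time change of $X$ making asymptotically $m/\theta$ jumps per unit time, so its diffusivity is $\sigma^2m/\theta=2a/\theta$.

**(I2) Harmonic coordinates** ([BB, MP]; Dario [D, Theorem 1]). The harmonic embedding $\Psi:\mathcal C\to\mathbb R^d$ is defined up to an additive constant and has stationary increments. The standard formula for the diffusivity reads
$$E_Q\Big[1_{\{0\in\mathcal C\}}\sum_{y\sim0}|\Psi(y)-\Psi(0)|^2\Big]=dm\sigma^2 .$$
Moreover, for some $C,\gamma>0$,
$$Q\Big(x,y\in\mathcal C,\ |\Psi(x)-\Psi(y)-(x-y)|>t\sqrt{\log(2+|x-y|)}\Big)\le Ce^{-t^\gamma/C}.$$
We normalise $\Psi$ to fix a point of $\mathcal C$ nearest to the origin.

**(I3) Cluster geometry.** Let $\mathcal C^b\supset\mathcal C$ be the set of sites joined by an open path to sup-distance $b$. Then $Q(0\in\mathcal C^b\setminus\mathcal C)\le Ce^{-cb}$ [G, Theorems 8.18 and 8.21]. Also, $Q_0$-almost surely, the graph distance from $0$ to $y$ is at most $C|y|$ for all but finitely many $y\in\mathcal C$ [AP, Corollary 1.3].

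**(I4) Quantitative Faber–Krahn inequality** [BDV]. Write $\lambda_1$ for the first Dirichlet eigenvalue of $-\Delta$. If $\Omega\subset\mathbb R^d$ is open and $B$ is a ball of the same finite volume, then
$$\lambda_1(\Omega)\ge\lambda_1(B)\big(1+c_d\mathcal A(\Omega)^2\big),\qquad \mathcal A(\Omega)=\inf_x\frac{|\Omega\triangle(x+B)|}{|\Omega|}.$$

**Conventions.** Fix $0<\varepsilon<1/(2d+6)$ and put
$$\ell=r^\varepsilon,\qquad \eta=\ell^{d+2}/r,\qquad b=\lceil\log^2n\rceil,\qquad R=\rho r.$$
We prove Theorems 1 and 2 with fixed multiples of $\varepsilon$ in the exponents, which suffices. Throughout, $n$ is large. Constants $c,C$ may depend on $d,p,\nu,\varepsilon$. In Sections 3 and 4 all estimates are uniform for $\nu$ in compact subsets of $(0,\infty)$.

## 3. Comparison with the continuum

Let $\square_*=[-2^K,2^K)^d$, where $5n\le2^K<10n$. Let $\mathcal G_n$ be the event that the following hold.

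* **(G1)** $T_y\le\ell$ for all $y\in\Lambda_{2n}$.
* **(G2)** $|\Psi(x)-x|\le\ell$ for all $x\in\mathcal C\cap\Lambda_n$.
* **(G3)** $\mathcal C^b$ and $\mathcal C$ agree in $\square_*$.
* **(G4)** For $\xi=1_{\mathcal C}-\theta$ and for $\xi=\mu-m$, every dyadic subcube $\square\subseteq\square_*$ of side $s\ge1$ satisfies $|\int_\square\xi|\le\ell s^{d/2}$.

We claim that $Q(\mathcal G_n^c)\le n^{-2}$. For (G1)–(G3), use (I1)–(I3) and union bounds.

For (G4), replace $\mathcal C$ by $\mathcal C^b$ in the definitions of $1_{\mathcal C}$ and $\mu$. This changes their means by at most $Ce^{-cb}$. The sites of $\square$ then split into at most $(2b+1)^d$ classes, each carrying at most $s^d$ independent bounded variables. By Hoeffding's inequality, each centred class sum exceeds $s^{d/2}\log n$ in absolute value with probability at most $2e^{-c\log^2n}$. A union bound proves the claim.

By Borel–Cantelli, almost surely $\mathcal G_n$ holds for all large $n$.

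**Lemma 4.** On $\mathcal G_n$, for either choice of $\xi$ and every Lipschitz $h$ with compact support in $(-5n,5n)^d$,
$$\Big|\int h\xi\Big|\le\ell^2\int|\nabla h|.$$

*Proof.* Let $h_j$ be obtained by averaging $h$ over the dyadic subcubes of side $2^j$. Then $\int h\xi=\int h_0\xi$ and
$$h_0=h_{K+1}+\sum_{j=0}^K(h_j-h_{j+1}).$$
Poincaré's inequality gives $\|h_j-h_{j+1}\|_{L^1}\le C2^j\int|\nabla h|$ and $\|h_{K+1}\|_{L^1}\le C2^K\int|\nabla h|$. If $g$ is constant on the subcubes of side $2^j$, then (G4) gives $|\int_{\square_*} g\xi|\le\ell2^{-jd/2}\|g\|_{L^1}$. Since $d\ge2$, summing over $j$ gives the bound $C\ell\log n\int|\nabla h|$. ∎

Approximating indicators by Lipschitz functions, we obtain
$$|\mathcal C\cap B|=\theta|B|+O(\ell^2r^{d-1})\tag{2}$$
for all balls $B$ of radius at most $2R$ centred in $[-4n,4n]^d$.

**Lemma 5.** Assume $\mathcal G_n$. Let $g$ be supported in $\mathcal C\cap\Lambda_{2n}$ and satisfy
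$$\sum_{y\in x+\Lambda_s}|g(y)|\le C\ell s^{d-1}/r\qquad(x\in\mathbb Z^d,\ 1\le s\le r).\tag{3}$$
Let $f=(r^{-2}-L)^{-1}g$ on $\mathcal C$ and $u=(\theta r^{-2}-a\Delta)^{-1}g$ on $\mathbb R^d$. Then $|u-f(x)|\le\eta$ on the cell of every $x\in\mathcal C$.

*Proof.* For $z\in[0,1)^d$, we have $f(x)-u(x+z)=\sum_y\mathcal K(y)g(y)$, where
$$\mathcal K(y)=\int_0^\infty e^{-t/r^2}\Big[p_t(x,y)-\theta^{-1}\int_{[0,1)^d}\bar p_t(x+z-y-z')\,dz'\Big]dt.$$
Put $k=|x-y|$. We show that, for $y\in\mathcal C\cap\Lambda_{2n}$,
$$|\mathcal K(y)|\le C\ell^d(1+k)^{1-d}e^{-ck/r}.\tag{4}$$

First consider $t\ge\max(\ell,k)$. By (I1) and the gradient bound for $\bar p_t$, the bracket is at most $Ct^{-(d+1)/2+\varepsilon}e^{-k^2/(Ct)}$ in absolute value. We have
$$t^\varepsilon e^{-t/(2r^2)}\le C\ell^2,\qquad e^{-t/(2r^2)-k^2/(2Ct)}\le e^{-ck/r},$$
$$\int_1^\infty t^{-(d+1)/2}e^{-k^2/(2Ct)}dt\le C(1+k)^{1-d}.$$
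So this part of the integral satisfies (4).

Now consider $t<\max(\ell,k)$. If $k\le\ell$, the bracket is bounded and the contribution is at most $C\ell$. If $k>\ell$, both terms of the bracket are at most $Ce^{-ck}$. For $p_t$ this is Davies' standard bound. Indeed, the symmetric part of $e^{\tau x_i}Le^{-\tau x_i}$ is at most $2(\cosh\tau-1)$, so
$$p_t(x,y)\le\exp\big(-\tau|x_i-y_i|+2t(\cosh\tau-1)\big),$$
and we take $\tau>0$ small. This proves (4).

By covering, (3) extends to all $s\ge1$ with an extra factor $C(1+s/r)$. Summing over dyadic annuli gives
$$|f(x)-u(x+z)|\le \frac{C\ell^{d+1}}r\sum_{j\ge0}(1+2^j/r)e^{-c2^j/r}\le\frac{C\ell^{d+1}\log r}r\le\eta.\qquad∎$$

## 4. The upper bound

For finite $D\subset\mathcal C$, define
$$J(D)=\max_{A\subset D}\big(|A|-b|\partial A|\big),\qquad H(D)=\nu J(D)+n\lambda(D).$$
Note that $0\le J(D)\le|D|$. If $\varphi:\mathcal C\to[0,1]$ is supported in $D$, integration over its level sets gives
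$$\sum_x\varphi(x)\le J(D)+b\sum_{\{x,y\}:\,x\sim y}|\varphi(x)-\varphi(y)|.\tag{5}$$

The following proposition is the main estimate. Feldman [F] obtained quantitative results for the related shape optimisation problem in periodic elliptic media. Step 2 below adapts a comparison argument from free boundary theory [AC].

**Proposition 6.** Assume $\mathcal G_n$, and let $D\subset\mathcal C\cap\Lambda_n$ satisfy $H(D)\le2\kappa r^d$. There are a finite set $D'$ with $D\subset D'\subset\mathcal C$ and a nonempty open set $\Omega\subset[-3n,3n]^d$ such that every $x\in\mathcal C$ whose cell meets $\Omega$ belongs to $D'$, and
$$\nu\theta|\Omega|+\tfrac12n\sigma^2\lambda_1(\Omega)+|D'\setminus D|\le H(D)+C\eta r^d.\tag{6}$$
Consequently, every $D\subset\mathcal C\cap\Lambda_n$ satisfies
$$H(D)\ge\kappa r^d-C\ell^{d+2}r^{d-1}.\tag{7}$$

*Proof.* By Faber–Krahn, the left side of (6) is at least $\kappa r^d$. Since (7) is trivial when $H(D)>2\kappa r^d$, it suffices to prove the first assertion.

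**Step 1: enlarging $D$.** A *move* chooses a site $x\in\mathcal C$ adjacent to the current set and an integer $1\le s\le r$, and adds $\mathcal C\cap(x+\Lambda_{3s})$ to the set. The move is *allowed* if it lowers $n\lambda(\cdot)$ by at least $\ell|\Lambda_{3s}|$. Starting from $D$, make allowed moves for as long as possible.

The sum of $|\Lambda_{3s}|$ over the moves is at most $2\kappa r^d/\ell=o(n)$. Each move increases the sup-norm radius of the set by at most $3s+1\le|\Lambda_{3s}|$. So the procedure stops at a set $D'\subset\Lambda_{2n-1}$.

Adding one site increases $J$ by at most $1+2db=o(\ell)$. Therefore
$$H(D')+|D'\setminus D|\le H(D).\tag{8}$$
Write $J=J(D')$ and $\lambda=\lambda(D')$. Then $J\le Cr^d$ and $\lambda\le Cr^{-2}$.

Let $f\ge0$ be a principal eigenfunction of $D'$ with $\max f=1$. By (5) for $f^2$ and Cauchy–Schwarz,
$$\frac{\|f\|^2}{2d}\le J+b\sqrt{2\lambda}\,\|f\|^2.$$
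Since $b\sqrt\lambda\to0$, it follows that $\|f\|^2\le Cr^d$.

**Step 2: the boundary flux.** On $\mathcal C$ we have $-Lf=\lambda\mu f-q$. Here $0\le q\le2d$, and $q$ is supported on sites outside $D'$ adjacent to $D'$.

Let $x$ be such a site and let $1\le s\le r$ be an integer. Choose $\psi:\mathcal C\to[0,1]$ equal to $1$ on $x+\Lambda_{2s}$, equal to $0$ off $x+\Lambda_{3s}$, and varying by at most $1/s$ along each edge. Then $\mathcal E(\psi)\le Cs^{d-2}$. Put $t=s/r$, so that $\|f+t\psi\|^2\le Cr^d$. Since no move is allowed,
$$-\frac{\ell|\Lambda_{3s}|}n\|f+t\psi\|^2\le\mathcal E(f+t\psi)-\lambda\|f+t\psi\|^2\le-2t\sum_yq(y)\psi(y)+t^2\mathcal E(\psi).$$
As $n=r^{d+2}$, this gives $\sum_{x+\Lambda_{2s}}q\le C\ell s^{d-1}/r$.

Any translate of $\Lambda_s$ that meets the support of $q$ lies in such a box $x+\Lambda_{2s}$. Hence
$$g:=(r^{-2}-L)f=(r^{-2}+\lambda\mu)f-q$$
satisfies (3).

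**Step 3: passing to the continuum.** Let $u$ be given by Lemma 5. Since $g$ is bounded with compact support, $u\in C^1\cap H^2$, and
$$-a\Delta u=g-\theta r^{-2}u.\tag{9}$$
From $g\le Cr^{-2}$ we get $u\le C$, and $-\Delta u\le Cr^{-2}$ on $\{u>0\}$.

The resolvent kernel decays exponentially on the scale $r$, so $\{u>\eta\}\subset[-3n,3n]^d$. If the cell of $x\in\mathcal C$ meets $\{u>\eta\}$, then Lemma 5 gives $f(x)>0$, so $x\in D'$.

At a maximum point $x_0$ of $f$ we have $u(x_0)\ge1-\eta$. By Kato's inequality, $u_+(y)+C|y-x_0|^2/r^2$ is subharmonic. So the average of $u_+$ over $B(x_0,cr)$ is at least $1/2$ for a small constant $c$. Setting
$$\Omega=\{u>3\eta\},\qquad w=(u-3\eta)_+,$$
we conclude that
$$\int w^2\ge cr^d.\tag{10}$$

**Step 4: the volume of $\Omega$.** Put $V(t)=|\{u>t\}|$ and $V_0=J/\theta$. For $\eta\le s<t$, let
$$h=\min\{(u-s)_+/(t-s),\,1\}.$$
For each $z\in[0,1)^d$, the function $x\mapsto h(x+z)$ on $\mathcal C$ is supported in $D'$. Apply (5) to it and integrate over $z$:
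$$\int h1_{\mathcal C}\le J+b\sum_{i=1}^d\int|h(y+e_i)-h(y)|\,dy\le J+db\int|\nabla h|.$$
Lemma 4 then gives $\theta V(t)\le J+2\ell^2\int|\nabla h|$.

Testing (9) against $h$ gives $(t-s)\int|\nabla h|^2\le Cr^{-2}V(s)$. Also, $\nabla h=0$ almost everywhere outside $\{s<u<t\}$. By Cauchy–Schwarz,
$$(V(t)-V_0)_+^2\le\frac{C\ell^4\,V(s)\,(V(s)-V(t))}{r^2(t-s)}.\tag{11}$$

We use (11) twice. First we show that $V(2\eta)\le2V_0+1$. Otherwise, for $\eta\le s<t\le2\eta$ with $t-s=1/r$, inequality (11) gives
$$V(t)\le C\ell^2r^{-1/2}V(s)\le V(s)/2.$$
At least $\ell$ such steps fit in $[\eta,2\eta]$. Hence $V(2\eta)\le(6n)^d2^{-\ell}<1$, a contradiction. In particular, $V(2\eta)\le Cr^d$.

Next put $W(t)=(V(2\eta+t)-V_0)_+$ and $M=\sup_{t>0}tW(t)$. This supremum is finite because $u$ is bounded. Applying (11) at the levels $2\eta+t/2$ and $2\eta+t$ gives
$$W(t)^2\le C\ell^4r^{d-2}\,W(t/2)/t.$$
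Thus $M^2\le C\ell^4r^{d-2}M$. Since $\eta\ge\ell^4/r$, we get $W(\eta)\le M/\eta\le Cr^{d-1}$. That is,
$$\theta|\Omega|\le J+Cr^{d-1}.\tag{12}$$

**Step 5: the eigenvalue of $\Omega$.** On $\Omega$ we have $u\ge w$, and Lemma 5 gives $g\le(r^{-2}1_{\mathcal C}+\lambda\mu)(w+4\eta)$. Test (9) against $w$. Since $w\le C$ and $|\Omega|\le Cr^d$,
$$a\int|\nabla w|^2\le\lambda m\int w^2+\int w^2\big[r^{-2}(1_{\mathcal C}-\theta)+\lambda(\mu-m)\big]+C\eta r^{d-2}.$$
In particular $\int|\nabla w|^2\le Cr^{d-2}$, and so $\int|\nabla(w^2)|\le Cr^{d-1}$. By Lemma 4, the middle term on the right is at most $C\ell^2r^{d-3}\le C\eta r^{d-2}$.

Now divide by $m\int w^2$. Since $w\in H_0^1(\Omega)$, (10) gives
$$\tfrac12\sigma^2\lambda_1(\Omega)\le\lambda+C\eta r^{-2}.$$
Together with (8) and (12), this proves (6). ∎

**Proof of the upper bound in Theorem 1.** We use the classical representation by obstacles (see [S]). Under an auxiliary law $\mathbb P$, let $D$ contain each site of $\mathcal C\cap\Lambda_n$ independently with probability $e^{-\nu}$. Then
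$$Z_n=\mathbb E\,P_0^\omega(\mathcal R_n\subset D).$$

Since $\mathcal C$ is infinite and connected, a finite set $A\subset\mathcal C$ is determined by $\partial A$. At most $Cn^d$ edges touch $\Lambda_n$. Therefore
$$\mathbb E\,e^{\nu J(D)}\le\sum_{A\subset\mathcal C\cap\Lambda_n}\mathbb P(A\subset D)\,e^{\nu|A|-\nu b|\partial A|}=\sum_{A\subset\mathcal C\cap\Lambda_n}e^{-\nu b|\partial A|}\le(1+e^{-\nu b})^{Cn^d}\le2.\tag{13}$$
By (1), (7) and (13), on $\mathcal G_n$,
$$Z_n\le Cn^{d/2}\,\mathbb E\big[e^{\nu J(D)-H(D)}\big]\le\exp\big(-\kappa r^d+C\ell^{d+2}r^{d-1}\big).\qquad∎\tag{14}$$

## 5. The lower bound

Let $\phi_1$ be a positive principal Dirichlet eigenfunction of the unit ball, extended by zero. It is radial and Lipschitz, and its inner normal derivative on the sphere is nonzero. Put $\phi(y)=\phi_1(y/R)$ and
$$\bar A=\theta v_dR^d,\qquad \bar M=m\int\phi^2,\qquad \bar\lambda=\frac{\sigma^2\lambda_*}{2R^2}.$$
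Then $\nu\bar A+n\bar\lambda=\kappa r^d$ and $a\int|\nabla\phi|^2=\bar\lambda\bar M$. The constants $c_1,c_2>0$ below depend only on $d,p,\nu$.

**Step 1: a gain at the boundary.** Define the stationary field
$$e(x)=\tfrac12\,1_{\{x\in\mathcal C\}}\sum_{y\sim x}\int_{\mathbb R^d}\big(\phi(\Psi(y)-z)-\phi(\Psi(x)-z)\big)^2dz.$$
We claim that
$$E_Q[e(0)]\le\bar\lambda\bar M-c_1r^{d-3}.\tag{15}$$

Let $U$ be uniform on $[0,1]$. For $v\in\mathbb R^d$, the fundamental theorem of calculus and radial symmetry give
$$\int(\phi(y+v)-\phi(y))^2dy=\frac{|v|^2}d\int|\nabla\phi|^2-\int\operatorname{Var}\big(v\cdot\nabla\phi(y+Uv)\big)\,dy.\tag{16}$$

Fix $k>1$ and suppose $1/k\le|v|\le k$. Consider the points $y=\zeta-sv$, where $s\in(1/3,2/3)$, $|\zeta|=R$, and the angle between $\zeta$ and $v$ is at most $\pi/4$. They form a set of measure at least $c(k)R^{d-1}$. For such $y$, the quantity $|v\cdot\nabla\phi(y+Uv)|$ is at least $c(k)/R$ when $U<1/3$, and is zero when $U>2/3$. So the last integral in (16) is at least $c(k)R^{d-3}$.

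Apply (16) to the increments of $\Psi$ along the edges at $0$. By (I2), the first term contributes exactly $a\int|\nabla\phi|^2$ to $E_Q[e(0)]$. Since $\sigma>0$, we can fix $k$ so that, with positive probability, one of these increments has length in $[1/k,k]$. This proves (15).

**Step 2: averaging over the centre.** For $z\in I=[-n/2,n/2]^d$, set
$$f_z(x)=\phi(\Psi(x)-z)1_{\{x\in\mathcal C\cap\Lambda_n\}},\qquad A_z=\{x\in\mathcal C:f_z(x)>0\},\qquad M_z=\|f_z\|^2.$$
Work on $\mathcal G_n$. By (G2),
$$\mathcal C\cap B(z,R-\ell)\subset A_z\subset \mathcal C\cap B(z,R+\ell).$$
Also, $f_z(x)^2=\phi(y-z)^2+O(\ell/r)$ for $y$ in the cell of $x\in\mathcal C$. So (2) and Lemma 4 give
$$|A_z|=\bar A+O(\ell^2r^{d-1}),\qquad M_z=\bar M+O(\ell^2r^{d-1}).\tag{17}$$

Write $\Lambda^\pm=\Lambda_{n/2\pm2R}$. By Fubini's theorem,
$$\int_I|A_z|\,dz\le v_dR^d|\mathcal C\cap\Lambda^+|,\qquad \int_IM_z\,dz\ge\sum_{x\in\Lambda^-}\mu(x)\int\phi^2,\qquad \int_I\mathcal E(f_z)\,dz\le\sum_{x\in\Lambda^+}e(x).$$
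Let $\langle Y\rangle=n^{-d}\int_IE_Q[1_{\mathcal G_n}Y_z]\,dz$. Both $R/n$ and $Q(\mathcal G_n^c)$ are $O(r^{-3})$. Stationarity and (15) therefore give
$$\langle|A_z|-\bar A\rangle\le Cr^{d-3},\qquad\langle\mathcal E(f_z)-\bar\lambda M_z\rangle\le-c_1r^{d-3}+Cr^{d-5}.\tag{18}$$

Put $Y_z=\nu|A_z|+n\mathcal E(f_z)/M_z-\kappa r^d$. Then
$$M_zY_z=\nu\bar M(|A_z|-\bar A)+n\big(\mathcal E(f_z)-\bar\lambda M_z\big)+\nu(M_z-\bar M)(|A_z|-\bar A).$$
By (17) and (18),
$$\langle M_zY_z\rangle\le-c_1r^{2d-1}+C\ell^4r^{2d-2}\le-\tfrac12c_1r^{2d-1}.$$
Since $0<M_z\le2\bar M$, the negative part of $Y_z$ satisfies $\langle(Y_z)_-\rangle\ge2c_2r^{d-1}$ for some $c_2>0$.

On the other hand, (7) gives $Y_z\ge H(A_z)-\kappa r^d\ge-C\ell^{d+2}r^{d-1}$. Hence, for some deterministic $z\in I$,
$$Q\big(\mathcal G_n,\ Y_z\le-c_2r^{d-1}\big)\ge c\,\ell^{-d-2}.\tag{19}$$

**Step 3: a good set near the origin.** For $x\in\mathbb Z^d$, let $F_x$ be the event that some $A\subset\mathcal C^b\cap(x+\Lambda_{2R})$ satisfies
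$$\nu|A|+n\lambda(A)\le\kappa r^d-c_2r^{d-1}.\tag{20}$$
Here $\lambda(A)$ is computed in the graph of all open edges. The event $F_x$ depends only on the edges in $x+\Lambda_{3R}$. By (19) and translation invariance, $Q(F_x)\ge c\ell^{-d-2}$.

There are at least $\ell^{3d}$ disjoint such boxes within distance $Cr\ell^3$ of the origin. The probability that all the corresponding events fail is at most $\exp(-c\ell^{2d-2})$, which is summable in $n$. Using (G3), we conclude that almost surely, for large $n$, some $A\subset\mathcal C\cap\Lambda_{Cr\ell^3}$ satisfies (20).

**Step 4: the strategy of the walk.** Let $x_*$ maximise a nonnegative principal eigenfunction of $A$. The eigenvalue equation gives
$$P^\omega_{x_*}(\mathcal R_k\subset A)\ge(1-\lambda(A))^k\qquad(k\ge0).$$
By (I3), an open path of length at most $Cr\ell^3$ joins $0$ to $x_*$. Force the walk to follow this path and then stay in $A$. Since $n\lambda(A)^2\le Cr^{d-2}$,
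$$\log Z_n\ge-Cr\ell^3-\nu|A|+n\log(1-\lambda(A))\ge-\kappa r^d+\tfrac12c_2r^{d-1}-Cr\ell^3.\tag{21}$$
If $p=1$, translate $A$ so that $x_*=0$. The term $Cr\ell^3$ then disappears. This completes the proof of Theorem 1. ∎

## 6. Proof of Theorem 2

Put $\Gamma=\ell^{d+3}r^{d-1}$ and $S=\sqrt{\Gamma r^d}=\ell^{(d+3)/2}r^{d-1/2}$. By (21), $Z_n\ge e^{-\kappa r^d-\Gamma}$.

Extend $\widehat P_n$ to the law of $(X,D)$ conditioned on $\{\mathcal R_n\subset D\}$, where $D$ is the random set of Section 4. Its path marginal is the measure in the theorem.

**The set $D$ almost contains a ball.** By (1) and (13),
$$\widehat P_n\big(H(D)>\kappa r^d+2\Gamma\big)\le Cn^{d/2}e^{-\Gamma}.$$
Outside this event, apply Proposition 6 and write $|\Omega|=v_d(tr)^d$. Then (6) and (I4) give
$$\Phi(t)+c\,t^{-2}\mathcal A(\Omega)^2+r^{-d}|D'\setminus D|\le\kappa+3\Gamma r^{-d}.$$
Since $\Phi''\ge c>0$, it follows that $|t-\rho|+\mathcal A(\Omega)\le CSr^{-d}$ and $|D'\setminus D|\le3\Gamma$.

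So there is a ball $B$ of radius $R$, centred in $\Lambda_{4n}$, with $|B\setminus\Omega|\le CS$. The cells of sites of $(\mathcal C\cap B)\setminus D'$ are disjoint from $\Omega$, and all but $Cr^{d-1}$ of them lie in $B$. Hence
$$|(\mathcal C\cap B)\setminus D|\le CS.$$

**The range almost contains this ball.** Given the path, the sites of $\mathcal C\setminus\mathcal R_n$ lie outside $D$ independently, each with probability at least $1-e^{-\nu}$. Suppose a fixed ball contains $k\ge S$ such sites. By Hoeffding's inequality, at least $(1-e^{-\nu})k/2$ of them lie outside $D$, except with probability $e^{-cS}$.

A union bound over the centres in $\Lambda_{4n}$ now shows that, with $\widehat P_n$-probability tending to one,
$$|(\mathcal C\cap B)\setminus\mathcal R_n|\le CS.\tag{22}$$

**The range is not larger.** We use exponential tilting, as is done for $p=1$ in [DFSX]. Note that $\kappa'(\nu)r^d=\bar A$. Put $\tau=Sr^{-d}$, so that $\tau S=\tau^2r^d=\Gamma$. The bound (14) is locally uniform in $\nu$, so it applies at $\nu-\tau$. Therefore
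$$\widehat P_n(N_n\ge\bar A+C'S)\le e^{-\tau(\bar A+C'S)}\frac{Z_n(\nu-\tau)}{Z_n(\nu)}\le e^{(C-C')\Gamma}.$$
This tends to zero for a large constant $C'$.

By (2), $|\mathcal C\cap B|=\bar A+O(S)$. Thus, with probability tending to one,
$$|\mathcal R_n\triangle(\mathcal C\cap B)|=N_n-|\mathcal C\cap B|+2|(\mathcal C\cap B)\setminus\mathcal R_n|\le CS.\qquad∎$$

## 7. Proof of Theorem 3

**Upper bound.** Fix any environment with $0\in\mathcal C$. If $N_n\le k$, then $\mathcal R_n$ lies in a connected set $A\subset\mathcal C$ of size $k$ containing $0$. Traversing a spanning tree shows that there are at most $(2d)^{2k}$ such sets.

Let $f$ be supported in $A$ with $\max|f|=1$. A path of length at most $k$ joins a maximum point of $|f|$ to $\mathcal C\setminus A$, so $\mathcal E(f)\ge1/k$. Since $\|f\|^2\le2dk$, we get $\lambda(A)\ge1/(2dk^2)$. By (1),
$$Z_n\le e^{-\nu k}+(2d)^{2k}\sqrt{2dk}\,e^{-n/(2dk^2)}.$$
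Taking $k=\lfloor c\,n^{1/3}\rfloor$ with $c$ small proves the upper bound.

**Lower bound.** We place the origin at the end of a long pipe. The same linear structures govern the Neumann Lifshitz tail of subcritical percolation [KM].

Let
$$U=\{-1,\dots,k\}\times\{-1,0,1\}^{d-1},\qquad A=\{0,e_1,\dots,(k-1)e_1\}.$$
The set $U\setminus A$ is the inner boundary of the box $U$, and it is connected in $\mathbb Z^d$. Call an edge *internal* if both its endpoints are in $U$. Consider two events.

1. Some site of $U\setminus A$ is joined to infinity by an open path using no internal edge.
2. The open internal edges are exactly those with both endpoints in $U\setminus A$, together with those of the segment from $0$ to $ke_1$.

The first event contains $\{0\in\mathcal C\}$, so it has probability at least $\theta$. The second is independent of the first, and has probability at least $e^{-Ck}$ because $p<1$.

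On their intersection, $0\in\mathcal C$. Until it reaches $ke_1$, the walk is a one-dimensional simple random walk reflected at $0$. The function $je_1\mapsto\cos(\pi j/2k)$ is an eigenfunction of the walk killed outside $A$. Its eigenvalue is $\cos(\pi/2k)$ and its maximum is at $0$. Hence
$$E_{Q_0}[Z_n]\ge e^{-Ck}e^{-\nu k}\cos^n(\pi/2k)\ge e^{-C(k+n/k^2)}.$$
Taking $k=\lceil n^{1/3}\rceil$ completes the proof. ∎
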